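# Weak Holomorphic Structures and Reflexive Sheaves in Supercritical Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a unitary $L^2$ connection on a complex manifold, whose curvature is square integrable and of type $(1,1)$, defines a reflexive coherent sheaf. This answers in every dimension a question of A. Paunoiu and T. Rivière, who treated Kähler surfaces. The statement fails for curvature in $L^p$ with $p<2$. As consequences, weak Hermitian Yang–Mills connections are smooth outside an analytic set of complex codimension 3, and the Bando–Siu extension theorem holds across every closed set of vanishing $(2n-2)$-dimensional measure. The main step is the construction of holomorphic frames when the energy is small at a single scale.

**MSC (2020):** 32L10 (primary); 32D20, 53C07, 58E15 (secondary).

## 1. Introduction

Gauge theory enters complex geometry through the theorem of Koszul and Malgrange [KM]. Let $A$ be a smooth $\mathfrak u(r)$-valued 1-form on an open subset of $\mathbb C^n$, with curvature $F_A=dA+A\wedge A$, and write $\alpha=A^{0,1}$. If
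$$F_A^{0,2}=\bar\partial\alpha+\alpha\wedge\alpha=0,\tag{1.1}$$
then the solutions of $\bar\partial s+\alpha s=0$ are the sections of a holomorphic vector bundle of rank $r$.

Variational problems control only the Yang–Mills energy $\int|F_A|^2$, and above real dimension 4 this allows very singular connections. Petrache and Rivière [PR1, PR2] introduced *weak connections* for this reason. These are $L^2$ forms with $L^2$ curvature which, on almost every 4-dimensional slice, are locally gauge equivalent to Sobolev connections. Their singularities can be dense. We work in the following class, which contains them and requires no condition on slices.

**Definition 1.1.** A *finite energy connection* of rank $r$ on a complex manifold $X$ is given on an open cover by $\mathfrak u(r)$-valued 1-forms $A\in L^2_{loc}$ with $F_A\in L^2_{loc}$. On overlaps these are related by a cocycle of gauge changes $A^g=g^{-1}dg+g^{-1}Ag$, with $g\in W^{1,2}_{loc}$ unitary. The connection is *integrable* if (1.1) holds.

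Paunoiu and Rivière [PaR] proved that an integrable $W^{1,2}$ connection on a Kähler surface defines a holomorphic vector bundle. For higher dimensions they asked:

*Does an integrable weak connection define a coherent sheaf, and is this sheaf reflexive?*

The closest result in dimension $n\ge3$ is due to Bando and Siu [BS]. They give a positive answer when $A$ is already smooth outside a closed set of locally finite $\mathscr H^{2n-4}$-measure. In general no open set of smoothness is available.

Even the notion of holomorphic section needs care. For $r=1$ and $\alpha=\bar\partial\psi$ with $\psi\in W^{2,2}$ real, the sections should be the functions $e^{-\psi}f$ with $f$ holomorphic. When $n\ge3$ these can fail to be integrable on any open set. We therefore allow a weight.

**Definition 1.2.** A measurable section $s$ is *holomorphic* if locally there is a real $\lambda\in W^{1,2}$ such that $\sigma=e^{-\lambda}s$ is bounded and
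$$\bar\partial\sigma+(\alpha+\bar\partial\lambda)\sigma=0\quad\text{in }\mathcal D'.\tag{1.2}$$
We denote by $\mathcal E_A$ the sheaf of holomorphic sections, taken up to null sets. A *frame* is a measurable $GL_r(\mathbb C)$-valued map $\varphi$ such that the columns of $\varphi$ are holomorphic for $A$, and those of $(\varphi^{-1})^T$ are holomorphic for the dual connection $-A^T$.

Our main result answers the question.

**Theorem 1.3.** *Let $A$ be an integrable finite energy connection of rank $r$ on a complex manifold of dimension $n\ge2$. Then $\mathcal E_A$ is a reflexive coherent sheaf of rank $r$. Outside an analytic set of complex codimension at least 3, every point has a neighbourhood on which $A$ admits a frame.*

Thus $A$ is the Chern connection of a measurable Hermitian metric on $\mathcal E_A$, equal to $\varphi^*\varphi$ in a frame. The exponent 2 is sharp. In Appendix B we exhibit an integrable connection on $\mathbb C^2$ which lies in $W^{1,p}\cap L^{2p}$ for every $1<p<2$, and whose sheaf is not coherent.

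Theorem 1.3 rests on an $\varepsilon$-regularity statement. We write $D^n_t$, or $D_t$, for the polydisc of radius $t$ about $0\in\mathbb C^n$. Using the Hilbert–Schmidt norm, we set
$$\ell(\varphi):=\log\big(1+|\varphi|^2+|\varphi^{-1}|^2\big).$$

**Theorem 1.4.** *For $n\ge2$ and $r\ge1$ there are $R,\varepsilon,C>0$ with the following property. Every integrable finite energy connection form $A$ on $D_R^n$ with $\|F_A\|_{L^2(D_R)}<\varepsilon$ has a frame $\varphi$ on $D_1^n$ with $\int_{D_1}\ell(\varphi)\le C$.*

No Morrey bound is assumed, and none follows from the hypotheses. We deduce two consequences.

**Corollary 1.5.** *Let $A$ be an integrable finite energy connection on a Kähler manifold $(X,\omega)$ of dimension $n\ge2$, with $\operatorname{tr}_\omega iF_A=c\operatorname{Id}$ for a constant $c$. Then, outside an analytic set of complex codimension at least 3, $A$ is locally gauge equivalent to a smooth connection.*

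Real codimension 6 is the bound conjectured by Tian [T] for higher-dimensional instantons. Here it is obtained for Hermitian Yang–Mills connections without assuming stationarity or partial regularity.

**Corollary 1.6.** *Let $S$ be a closed subset of a complex manifold $X$ of dimension $n\ge2$, with $\mathscr H^{2n-2}(S)=0$. Every Hermitian holomorphic vector bundle on $X\setminus S$ whose curvature is in $L^2_{loc}(X)$ extends uniquely to a reflexive sheaf on $X$.*

This gains two dimensions over [BS]. It becomes false if $\mathscr H^{2n-2}(S)$ is only locally finite (Appendix B).

Our starting point is the method of Caniato and Rivière [CR], who construct Coulomb gauges for weak connections in real dimension 5. They select by averaging a grid whose 4-dimensional faces carry little energy. They fix gauges on the faces by the theory in critical dimension, discard the connection elsewhere, and rebuild it from the faces.

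We apply this scheme to three families of complex slices. The harmonic extensions of [CR] do not preserve (1.1), so the rebuilding needs a different tool. Frames on the slices of small energy are related by a matrix cocycle $g_1g_2g_3=1$, where $g_k$ is holomorphic in one block of variables and only measurable in the other two. The new ingredient is a theorem that trivializes such cocycles.

Several other ideas are borrowed. Lemma 3.4 is a version of the cross theorem of Siciak [Sic] and Shiffman [Sh2]. Separate analyticity was applied to weak holomorphic subbundles by Uhlenbeck and Yau [UY], and Newton iteration to integrability problems by Webster [W]. The final use of Siu's slicing theorem follows [BS].

### Organization of the paper

Section 2 treats holomorphic sections and the case $n=2$. Section 3 introduces admissible sets and polynomial approximation on them. Section 4 trivializes bounded cocycles, and Section 5 replaces boundedness by a Sobolev bound. Section 6 proves the results above. Appendix A contains the gauge extraction in real dimension 4, and Appendix B the examples.

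## 2. The building blocks

### 2.1. Holomorphic sections and slicing

Constants $C$ depend only on $n$ and $r$ unless otherwise indicated. On $\mathbb C^n$ we put $\omega=i\partial\bar\partial|z|^2$.

In (1.2) we have $\bar\partial\sigma\in L^2_{loc}$, so $\sigma\in W^{1,2}_{loc}$. By the product rule in $W^{1,2}\cap L^\infty$, the weight $\lambda$ may be replaced by any larger one. The same rule shows that $\mathcal E_A$ is a sheaf of $\mathcal O$-modules, invariant under gauge changes. It also shows that pairing holomorphic sections for $A$ and $-A^T$ gives a holomorphic section for the trivial connection.

Since $dA\in L^1_{loc}$, the mollifications of $A$ satisfy
$$A_\delta\to A\ \text{ in }L^2_{loc},\qquad F_{A_\delta}\to F_A\ \text{ in }L^1_{loc}.\tag{2.1}$$
Along a subsequence, (2.1) holds on almost every member of a given family of parallel complex affine subspaces. Hence $A$ restricts on almost every slice to a finite energy connection, whose curvature is the restriction of $F_A$. Holomorphic sections and frames also restrict to almost every slice, by Fubini's theorem.

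**Lemma 2.1.** *Let $A$ be an integrable finite energy connection on $U\subset\mathbb C^n$. Let $s$ be a measurable section and $\ell_s=\log(1+|s|^2)$.*

*(i) If $n=1$, then $s$ is holomorphic if and only if $s\in L^4_{loc}$ and $\bar\partial s+\alpha s=0$. In that case $s$ is locally bounded.*

*(ii) If $s$ is holomorphic, then $\ell_s\in L^1_{loc}$ and*
$$i\partial\bar\partial\ell_s\ge-\frac{\langle iF_As,s\rangle}{1+|s|^2}\ge-C|F_A|\,\omega.\tag{2.2}$$

*(iii) If $s$ is holomorphic on almost every coordinate line and $\ell_s\in L^1_{loc}$, then $s$ is holomorphic. If moreover $\ell_s\in L^1(D_{2t})$ and $F_A\in L^2(D_{2t})$, there is $\Lambda\ge0$ with*
$$\ell_s\le Ct^{-2n}\int_{D_{2t}}\ell_s+\Lambda\ \text{ on }D_t,\qquad\|\Lambda\|_{W^{1,2}(D_t)}\le C(t)\|F_A\|_{L^2(D_{2t})}.\tag{2.3}$$

*(iv) If $A$ is smooth, the holomorphic sections are the smooth solutions of $\bar\partial s+\alpha s=0$.*

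**Proof of Lemma 2.1.** Let $n=1$. If $s=e^\lambda\sigma$ is holomorphic, then $e^\lambda\in L^p_{loc}$ for all $p<\infty$ by Trudinger's inequality. The product rule gives $\bar\partial s+\alpha s=0$.

Conversely, an $L^4_{loc}$ solution lies in $W^{1,4/3}_{loc}$, so the equation is preserved by gauge changes. Apply Proposition A.1 at a small scale to the pull-back of $A$ to $\mathbb C^2$, and restrict to a generic line. This gives local gauges in which $A\in W^{1,2}$. In such a gauge, elliptic regularity gives successively $s\in W^{1,3}_{loc}\subset C^0$, then $s\in W^{1,p}_{loc}$ for all $p<\infty$, and then $s\in W^{2,2}_{loc}$. This proves (i).

This regularity also justifies the usual computation of $i\partial\bar\partial\log|(1,s)|^2$, which gives (2.2) for $n=1$. In general $\ell_s\le C+2\lambda^+$ locally, and (ii) follows by slicing with lines of each direction.

For (iii), summing over the coordinate directions gives $\Delta\ell_s\ge-C|F_A|$. Let $\Lambda\ge0$ be the Green potential of $C|F_A|\mathbf 1_{D_{2t}}$ in a larger ball. Then $\ell_s-\Lambda$ is subharmonic, and (2.3) is the mean value inequality. In particular $e^{-\Lambda}s$ is locally bounded. It satisfies (1.2) with $\lambda=\Lambda$ on almost every coordinate line, hence in $\mathcal D'$.

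If $A$ is smooth, then $\Lambda$ is bounded. Holomorphic sections are then locally bounded weak solutions of $\bar\partial s+\alpha s=0$, which proves (iv). ∎

By (iv), a frame $\varphi$ identifies $\mathcal E_A$ with $\mathcal O^r$ through $s\mapsto\varphi^{-1}s$. Two frames differ by a holomorphic $GL_r$-valued map.

The pair $(\varphi,(\varphi^{-1})^T)$ is a section for a direct sum of copies of $A$ and $-A^T$. Hence Lemma 2.1 applies to frames, with $\ell(\varphi)$ in place of $\ell_s$. Note also that $\ell(\varphi\varphi')\le\ell(\varphi)+\ell(\varphi')$.

### 2.2. Frames in critical dimension

The next statement is a local form of the theorem in [PaR]. We include a proof because we need uniform constants.

**Proposition 2.2.** *Theorem 1.4 holds for $n=2$.*

**Proof of Proposition 2.2.** By scaling and Proposition A.1, it suffices to find a frame with the required bound on the ball $B_{1/2}$ when $\|A\|_{W^{1,2}(B_1)}\le\varepsilon$. Choose a concentric ball $B$ of radius in $(3/4,1)$ whose boundary $\Sigma$ satisfies $\|\alpha\|_{W^{1,2}(\Sigma)}\le C\varepsilon$. Then
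$$\|\alpha\|_{L^4(B)}+\|\alpha\|_{L^6(\Sigma)}\le C\varepsilon.$$

We use two operators. The Bochner–Martinelli operator $T$ is convolution with first derivatives of the Newtonian kernel. It satisfies $\beta=\bar\partial T\beta+T\bar\partial\beta$ for compactly supported currents of type $(0,1)$ or $(0,2)$. By Krantz [Kr], for $p>6$ there is a bounded linear operator $\mathsf S$, from the smooth $\bar\partial$-closed $(0,1)$-forms in $L^p(B)$ to $C^0(\overline B)$, with $\bar\partial\mathsf S\eta=\eta$.

For a pair of matrix functions $(\varphi,\varphi_\Sigma)\in L^{36}(B)\times L^{27}(\Sigma)$, put
$$\eta=T(\bar\partial\mathbf 1_B\wedge\alpha\varphi_\Sigma)|_B,\qquad \mathsf L(\varphi,\varphi_\Sigma)=T(\mathbf 1_B\alpha\varphi)+\mathsf S\eta.$$
We have $\alpha\varphi\in L^{18/5}(B)$. So the first term of $\mathsf L$ lies in $W^{1,18/5}(B)\subset L^{36}(B)$ and has trace in $L^{27}(\Sigma)$. The form $\eta$ is smooth and $\bar\partial$-closed in $B$. Since $\alpha\varphi_\Sigma\in L^{54/11}(\Sigma)$, the dual of the trace inequality gives $\eta\in L^{72/11}(B)$, and $72/11>6$.

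Thus $\mathsf L$, together with its boundary values, is an operator of norm at most $C\varepsilon$ on the space of pairs. For small $\varepsilon$ we solve $\varphi=1-\mathsf L\varphi$ in that space, and $\|\varphi-1\|_{L^{36}(B)}\le C\varepsilon$.

Let $\beta=\bar\partial\varphi+\alpha\varphi\in L^2(B)$. Approximate the first term of $\mathsf L\varphi$ by smooth functions in $W^{1,18/5}(B)$, and the second by its dilates. Stokes' theorem and (1.1) give
$$\bar\partial(\mathbf 1_B\alpha\varphi)=\bar\partial\mathbf 1_B\wedge\alpha\varphi_\Sigma-\mathbf 1_B\,\alpha\wedge\beta.$$
The homotopy formula for $\mathbf 1_B\alpha\varphi$ now reads $\beta=-T(\mathbf 1_B\alpha\wedge\beta)$ in $B$. Since $T$ maps $L^{4/3}$ to $L^2$, we get $\|\beta\|_{L^2}\le C\varepsilon\|\beta\|_{L^2}$. Hence $\beta=0$.

The dual connection gives in the same way a matrix $\psi$ with $\bar\partial\psi=\psi\alpha$. The product $\psi\varphi$ is holomorphic and $L^{18}$-close to 1, hence uniformly close to 1 on $B_{1/2}$. There $\varphi^{-1}=(\psi\varphi)^{-1}\psi$. By Lemma 2.1, $\varphi$ is a frame on $B_{1/2}$, and $\int_{B_{1/2}}\ell(\varphi)\le C$. ∎

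**Corollary 2.3.** *Every integrable finite energy connection on a bidisc has a global frame.*

**Proof of Corollary 2.3.** The energy is scale invariant, so Proposition 2.2 gives a frame near each point. The transition maps define a holomorphic vector bundle, which is trivial by Grauert's Oka principle [G]. ∎

**Remark 2.4.** We shall choose frames, weights and holomorphic functions on slices depending on a parameter. These objects lie in Polish spaces, with convergence in measure for frames. Once the weights in (1.2) are included among the data, the conditions imposed on them are Borel. By the Jankov–von Neumann theorem [Ke, 18.1], the choices can be made measurably in the parameter. We always do so, and we use jointly Borel representatives.

## 3. Admissible sets and polynomial approximation

### 3.1. Admissible measures

Let $\vartheta=2^{-n-1}$. Let $\nu$ be the law of $\sum_{l\ge1}\epsilon_l\vartheta^l$, where the $\epsilon_l$ are independent and uniform in $\{0,1\}$. For $m\le n$ and $t\in D_1^m$, let $\mu^t$ be the translate by $t$ of the Cantor measure $\nu^{\otimes m}$. Let $\mathfrak m$ be normalized Lebesgue measure on $D_4^m$. The average of $\mu^t$ over $t$ is at most $C\mathfrak m$.

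**Definition 3.1.** An *admissible set* in $\mathbb C^m$ is a Borel set $K\subset D_4^m$, together with one of the measures $\mu=\mathfrak m$ or $\mu=\mu^t$, such that $\mu(K)>1/4$. The words "almost everywhere on $K$" and the space $L^\infty(K)$ refer to $\mu$.

Cantor measures are useful because Sobolev functions are bounded on their generic translates.

**Lemma 3.2.** *For every Borel function $\Lambda\in W^{1,1}(D_4^m)$,*
$$\int_{D_1^m}\|\Lambda\|_{L^\infty(\mu^t)}\,dt\le C\|\Lambda\|_{W^{1,1}}.$$

**Proof of Lemma 3.2.** For $c\in\operatorname{supp}\nu^{\otimes m}$, let $c_l$ be its truncation after $l$ digits. It takes $2^{ml}$ values. The function
$$\Theta(t)=|\Lambda(t)|+\sum_{l\ge1}\sum_{c_l}|\Lambda(t+c_l)-\Lambda(t+c_{l-1})|$$
has integral at most $\|\Lambda\|_{L^1}+C\sum_l2^{ml}\vartheta^l\|\nabla\Lambda\|_{L^1}$, and it dominates every $|\Lambda(t+c_l)|$. Since $\Lambda(t+c_l)\to\Lambda(t+c)$ in $L^1(dt\otimes\nu^{\otimes m})$, it also dominates $|\Lambda(t+c)|$ almost everywhere. ∎

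Admissible sets are nevertheless large enough to control polynomials.

**Lemma 3.3.** *There is $\kappa=\kappa(n)\ge1$ such that the following hold for every admissible $K$ and every $L\ge4$.*

*(i) A holomorphic function on $D_L$ that vanishes almost everywhere on $K$ is zero.*

*(ii) Every polynomial $p$ of degree at most $a$ satisfies $\sup_{D_L}|p|\le(\kappa L)^a\|p\|_{L^\infty(K)}$.*

**Proof of Lemma 3.3.** Each measure $\mu$ is a product of measures on $\mathbb C$ giving mass at most $Cs^{1/(n+1)}$ to discs of radius $s$. These have no atoms, so (i) follows from Fubini's theorem.

For (ii), assume only $\mu(K)\ge c>0$. If $m=1$, then
$$\frac1{\mu(K)}\int_K\log|z-b|\,d\mu(z)\ge\log(1+|b|)-C(c)\qquad\text{for all }b\in\mathbb C.$$
Summing over the roots of $p$ gives $\sup_{D_1}|p|\le e^{C(c)a}\|p\|_{L^\infty(K)}$.

If $m>1$, the values of the first coordinate over which the fibre of $K$ has measure at least $c/2$ form a set of measure at least $c/2$. Induction on the fibres, followed by the case $m=1$, gives the bound on $D_1$. Finally $\sup_{D_L}|p|\le L^a\sup_{D_1}|p|$, by restriction to lines through the origin. ∎

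### 3.2. Algebras of partially holomorphic functions

Let $K=\prod_jK_j$ be a product of two or three admissible sets $K_j\subset\mathbb C^{m_j}$, with variables $z_j$. Functions on $K$ take values in $r\times r$ matrices, and $\|\cdot\|_\infty$ is the essential supremum of the operator norm.

For a set $I$ of indices, let $\mathcal P_I^a$ consist of the functions that are polynomials of degree at most $a$ in each block $z_i$, $i\in I$, with bounded measurable coefficients depending on the other blocks. For $\rho>1$ define
$$\|f\|_{I,\rho}=\inf\Big\{\sum_{a\ge0}\rho^a\|p_a\|_\infty\ :\ f=\sum_ap_a,\ p_a\in\mathcal P^a_I\Big\}.$$
The functions of finite norm form a unital Banach algebra $\mathcal A_I^\rho$. The norm dominates $\|f\|_\infty$, and it increases with $I$ and $\rho$. We use three facts.

First, let $f$ be holomorphic in $z_k\in D_L$ and bounded by $M$, where $L\ge8\rho$. Expansion in homogeneous polynomials gives
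$$\|f-f|_{z_k=0}\|_{k,\rho}\le8M\rho/L.\tag{3.1}$$

Second, let $|I|\le2$ and $\rho\ge(\kappa L)^2$. By Lemma 3.3, for almost every value of the remaining variables, each $f\in\mathcal A_I^\rho$ has a unique holomorphic extension to $z_i\in D_L$, $i\in I$. The extension is bounded by $\|f\|_{I,\rho}$. By uniqueness it respects products.

Third, there is a projection $P_j^a$ of $L^\infty(K_j)$ onto the polynomials of degree at most $a$, of norm at most $2(a+1)^n$. To construct it, take an Auerbach basis $(e_l)$ of the scalar polynomials, that is, a basis of unit vectors whose dual functionals have norm one. Represent these functionals by functions $e_l^*\in L^1(K_j)$ of norm at most 2, and set $P_j^af=\sum_le_l\int fe_l^*$.

We let $P_j^a$ act on functions on $K$ in the variable $z_j$. Projections in different variables commute, and
$$\|(1-P_k^a)f\|_\infty\le3(a+1)^n\rho^{-a-1}\|f\|_{k,\rho}.\tag{3.2}$$

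**Lemma 3.4.** *Let $L\ge4$ and put $L^\sharp=32(\kappa L)^2$. Let $f_1:D_{L^\sharp}\times K_2\to GL_r$ and $f_2:K_1\times D_{L^\sharp}\to GL_r$ be measurable, with $f_k$ holomorphic in $z_k$. Suppose that $f_1=f_2$ almost everywhere on $K_1\times K_2$.*

*Then there is a unique holomorphic $f:D_L\times D_L\to GL_r$ that equals $f_1$ for almost every $z_2\in K_2$ and equals $f_2$ for almost every $z_1\in K_1$. If $\ell(f_1)\le M$ and $\ell(f_2)\le M$ over admissible subsets of $K_2$ and $K_1$ respectively, then $\ell(f)\le M+C$.*

**Proof of Lemma 3.4.** Put $\rho=2(\kappa L)^2$, and suppose first that $|f_k|\le M'$ for $z_k\in D_{8\rho}$. By (3.1), the common value $f$ on $K_1\times K_2$ satisfies $\|f\|_{k,\rho}\le2M'$ for $k=1,2$. Since $1-P_1^aP_2^a=(1-P_1^a)+P_1^a(1-P_2^a)$, estimate (3.2) gives
$$\|f-P_1^aP_2^af\|_\infty\le CM'(a+1)^{2n}\rho^{-a}.$$
By telescoping, $\|f\|_{\{1,2\},\rho/2}\le CM'$. Hence $f$ extends holomorphically to $D_L\times D_L$ with this bound. It agrees with $f_1$ and $f_2$ by Lemma 3.3(i).

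In general, exhaust $K_1$ and $K_2$ by admissible subsets over which the $f_k$ are bounded on $D_{8\rho}$. The extensions coincide by Lemma 3.3(i). The same argument applied to $f_k^{-1}$ produces $f^{-1}$ and its bound. ∎

Expressing sections in the frame of Corollary 2.3, we obtain the following.

**Corollary 3.5.** *Let $A$ be an integrable finite energy connection on $D^2_{L^\sharp}$, and let $K_1,K_2\subset\mathbb C$ be admissible for $\mathfrak m$. Let $\varphi$ be measurable on $(K_1\times D_{L^\sharp})\cup(D_{L^\sharp}\times K_2)$, and suppose it is a frame on almost every line of this cross. Then there is a frame on $D_L^2$ that agrees with $\varphi$ almost everywhere on the part of the cross inside $D_L^2$.*

## 4. The first trivialization: bounded cocycles

From now on $K=K_1\times K_2\times K_3$. Indices are taken modulo 3, and $\hat\jmath=\{j+1,j+2\}$.

**Definition 4.1.** A *cocycle of radius $L$* over $K$ is a triple of measurable $GL_r$-valued maps $g_k$ such that:

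- $g_k$ is defined for $z_{k+1}\in K_{k+1}$, $z_{k+2}\in K_{k+2}$, $z_k\in D_L$, and is holomorphic in $z_k$;
- $g_1g_2g_3=1$ almost everywhere on $K$.

A *trivialization of radius $L$* is a triple of measurable $GL_r$-valued maps $u_j$ such that:

- $u_j$ is defined for $z_j\in K_j$ and $z_{j+1},z_{j+2}\in D_L$, and is holomorphic in $(z_{j+1},z_{j+2})$;
- $g_ku_{k+2}=u_{k+1}$ for almost every $(z_{k+1},z_{k+2})\in K_{k+1}\times K_{k+2}$ and all $z_k\in D_L$.

We begin with cocycles close to the identity.

**Lemma 4.2.** *For every $\rho\ge3$ there is $\eta>0$, independent of $K$, with the following property. If $\|g_k-1\|_{k,\rho^2}\le\eta$ and $g_1g_2g_3=1$ on $K$, then there are invertible $u_j\in\mathcal A^\rho_{\hat\jmath}$ with $\|u_j^{\pm1}\|_{\hat\jmath,\rho}\le2$ and $g_ku_{k+2}=u_{k+1}$ on $K$.*

**Proof of Lemma 4.2.** We run a Newton iteration that converges rapidly in $L^\infty$ and remains bounded in the analytic norms.

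**Step 1: the linearized problem.** Suppose that $g_k=1+f_k$ satisfy $g_1g_2g_3=1$ and
$$\|f_k\|_\infty\le\varepsilon\le\tfrac12,\qquad\|f_k\|_{k,\tau}\le1,\qquad\rho\le\tau\le\rho^2.\tag{4.1}$$
Let $0<\delta<1$ and $\tau'=\tau^{1-\delta}$. Put $N=\lceil2\log(1/\varepsilon)\rceil$, so that $\tau^{-N}\le\varepsilon^2$. The letter $H$ denotes quantities of the form $CN^C$. We construct $v_1,v_2,v_3$ such that
$$\|v_j\|_\infty\le H\varepsilon,\qquad\|v_j\|_{\hat\jmath,\tau'}\le H\varepsilon^\delta,\qquad\|f_k-v_{k+1}+v_{k+2}\|_\infty\le H\varepsilon^2.\tag{4.2}$$

Put $Q_j^a=P_j^a-P_j^{a-1}$ for $0\le a\le N$, where $P_j^{-1}=0$, and $Q_j^{N+1}=1-P_j^N$. For $\mathbf a\in\{0,\dots,N+1\}^3$ let
$$f_k^{\mathbf a}=Q_1^{a_1}Q_2^{a_2}Q_3^{a_3}f_k,$$
so that $f_k=\sum_{\mathbf a}f_k^{\mathbf a}$. The cocycle identity gives $\|f_1+f_2+f_3\|_\infty\le4\varepsilon^2$. Together with (3.2), this yields
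$$\|f_k^{\mathbf a}\|_\infty\le H\min(\varepsilon,\tau^{-a_k}),\qquad\|f_1^{\mathbf a}+f_2^{\mathbf a}+f_3^{\mathbf a}\|_\infty\le H\varepsilon^2.\tag{4.3}$$
Let $\tilde f_k^{\mathbf a}=f_k^{\mathbf a}$ if $a_k\le N$, and $\tilde f_k^{\mathbf a}=0$ otherwise. Then $\|f_k^{\mathbf a}-\tilde f_k^{\mathbf a}\|_\infty\le H\varepsilon^2$.

For each $\mathbf a$, choose $k$ for which $a_k$ is smallest, and set
$$v_k^{\mathbf a}=0,\qquad v_{k+1}^{\mathbf a}=-\tilde f_{k+2}^{\mathbf a},\qquad v_{k+2}^{\mathbf a}=\tilde f_{k+1}^{\mathbf a}.$$
By (4.3), $\|f_l^{\mathbf a}-v_{l+1}^{\mathbf a}+v_{l+2}^{\mathbf a}\|_\infty\le H\varepsilon^2$ for $l=1,2,3$.

If $v_{k+2}^{\mathbf a}\ne0$, then $a_k\le a_{k+1}\le N$. So $v_{k+2}^{\mathbf a}$ is a polynomial of degree at most $a_{k+1}$ in both $z_k$ and $z_{k+1}$, and
$$\|v_{k+2}^{\mathbf a}\|_{\{k,k+1\},\tau'}\le H\tau^{(1-\delta)a_{k+1}}\min(\varepsilon,\tau^{-a_{k+1}})\le H\varepsilon^\delta.$$
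The same reasoning applies to $v_{k+1}^{\mathbf a}$. There are $(N+2)^3$ multi-indices, so $v_j=\sum_{\mathbf a}v_j^{\mathbf a}$ satisfies (4.2).

We also have
$$\|f_k\|_{k,\tau'}\le H\varepsilon^\delta.\tag{4.4}$$
Indeed, the terms $Q_k^af_k$ with $a\le N$ are estimated as above. If $f_k=\sum_bp_b$ with $p_b\in\mathcal P_k^b$, the remaining term is $\sum_{b>N}(1-P_k^N)p_b$. Its norm is therefore at most $H\tau^{-\delta N}\|f_k\|_{k,\tau}\le H\varepsilon^\delta$.

**Step 2: the iteration.** If $H\varepsilon^\delta\le1/2$, define
$$g_k'=(1+v_{k+1})^{-1}g_k(1+v_{k+2}).$$
Then $g_1'g_2'g_3'=1$. Both $v_{k+1}$ and $v_{k+2}$ lie in $\mathcal A_k^{\tau'}$, so (4.2) and (4.4) give
$$\|g_k'-1\|_\infty\le H\varepsilon^2,\qquad\|g_k'-1\|_{k,\tau'}\le H\varepsilon^\delta.$$
At stage $l\ge0$ take
$$\varepsilon_l=\eta^{(3/2)^l},\qquad\delta_l=\frac1{4(l+1)^2},\qquad\tau_0=\rho^2,\qquad\tau_{l+1}=\tau_l^{1-\delta_l}.$$
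Since $\sum_l\delta_l<1/2$, we have $\tau_l\ge\rho$. The factors $H_l$ are polynomial in $(3/2)^l\log(1/\eta)$. Hence, for $\eta$ small and all $l$,
$$H_l\varepsilon_l^2\le\varepsilon_{l+1},\qquad H_l\varepsilon_l^{\delta_l}\le2^{-l-4}.$$
Thus (4.1) holds at every stage.

The products $u_j=(1+v_j^{(0)})(1+v_j^{(1)})\cdots$ converge in $\mathcal A_{\hat\jmath}^\rho$, and $\|u_j-1\|_{\hat\jmath,\rho}\le1/2$. The iterated cocycles tend to 1 in $L^\infty$, so $u_{k+1}^{-1}g_ku_{k+2}=1$. ∎

A bounded cocycle of large radius can be brought close to the identity.

**Proposition 4.3.** *For $B>0$ and $L\ge4$ there is $L_0\ge L$, independent of $K$, with the following property. Every cocycle of radius $L_0$ with $\ell(g_k)\le B$ has a trivialization of radius $L$ with $\ell(u_j)\le C(B)$.*

**Proof of Proposition 4.3.** Let $\rho=(\kappa L)^2$ and $\gamma_k=g_k|_{z_k=0}$, a function of $(z_{k+1},z_{k+2})$. We write $\approx$ for equality up to $C(B)\rho^2/L_0$ in $L^\infty$. By (3.1),
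$$\|g_k-\gamma_k\|_{k,\rho^2}\le C(B)\rho^2/L_0,$$
and therefore $\gamma_1\gamma_2\gamma_3\approx1$.

By Fubini's theorem, choose $p_1\in K_1$ and $p_3\in K_3$ such that this relation holds almost everywhere on $\{z_3=p_3\}$, on $\{z_1=p_1\}$, and on their intersection. Define
$$b_1(z_1)=\gamma_2(p_3,z_1)^{-1},\qquad b_2(z_2)=\gamma_1(z_2,p_3),\qquad b_3(z_3)=\gamma_2(z_3,p_1)\,b_1(p_1).$$
The relation at $z_3=p_3$ gives $\gamma_3\approx b_1b_2^{-1}$. The relation at $z_1=p_1$ then gives $\gamma_1\approx b_2b_3^{-1}$. Consequently $\gamma_2\approx b_3b_1^{-1}$.

The matrices $b_{k+1}$ and $b_{k+2}$ do not depend on $z_k$. Hence, for large $L_0$, the cocycle $b_{k+1}^{-1}g_kb_{k+2}$ satisfies the hypothesis of Lemma 4.2. Let $\tilde u_j$ be the resulting maps. The holomorphic extensions of $u_j=b_j\tilde u_j$ form the required trivialization, since the identities extend from $K_k$ to $D_L$ by Lemma 3.3(i). ∎

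## 5. The second trivialization: cocycles with Sobolev bounds

The cocycles produced by frames are unbounded. A set of nearly full measure need not contain a product of sets of positive measure, so we cannot simply restrict to the set where they are bounded. We pass instead through generic Cantor sets and then return to Lebesgue measure.

**Proposition 5.1.** *There is $\theta=\theta(n)\in(0,1/100)$ such that, for all $M>0$ and $L\ge4$, there is $L_0\ge L$ with the following property.*

*Let $G_j\subset D_4^{m_j}$ be Borel sets with $\mathfrak m(G_j)\ge1-\theta$, and let $(g_k)$ be a cocycle of radius $L_0$ over $G_1\times G_2\times G_3$. Suppose that, for $\{i,j,k\}=\{1,2,3\}$,*
$$\sup_{z_k\in D_{L_0}}\ell(g_k)\le\Lambda_{ij}(z_i,z_j)+\Lambda_{ji}(z_j,z_i)\quad\text{a.e. on }G_i\times G_j,\tag{5.1}$$
*where $\Lambda_{ij}\ge0$ is Borel and $\|\Lambda_{ij}(z_i,\cdot)\|_{W^{1,1}(D_4)}\le M$ for $z_i\in G_i$. Then there is a trivialization of radius $L$ with*
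$$\int_{G_j}\ \sup_{D_L\times D_L}\ell(u_j)\ dz_j\le C(M).\tag{5.2}$$

**Proof of Proposition 5.1.**

**Step 1: choice of admissible sets.** Choose $t_j\in D_1^{m_j}$ independently and uniformly, and put $\mu_j=\mu^{t_j}$. Almost surely, (5.1) and the cocycle identity hold almost everywhere for each product measure whose $j$-th factor is either $\mu_j$ or $\mathfrak m$. Let
$$K_i=\big\{z_i\in G_i:\ \|\Lambda_{ij}(z_i,\cdot)\|_{L^\infty(\mu_j)}\le M'\text{ for both }j\ne i\big\}.$$
By Lemma 3.2, the expectation of $1-\mu_i(K_i)$ is at most $C\theta+CM/M'$. We fix $\theta$ and $M'=M'(M)$ so that this is at most $1/100$. The functions
$$\Theta_j(z_j)=\sum_{i\ne j}\int_{K_i}(\Lambda_{ij}+\Lambda_{ji})\,d\mu_i$$
have expected $L^1(G_j)$-norm at most $CM$. By Markov's inequality we can fix the $t_j$ so that the almost sure statements hold and
$$\mu_i(K_i)\ge\tfrac12,\qquad\int_{G_j}\Theta_j\,dz_j\le CM.$$

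Over $K_1\times K_2\times K_3$ we have $\ell(g_k)\le2M'$ up to null sets. For $L_0$ large, Proposition 4.3 gives a trivialization $(\hat u_j)$ of radius $L^\sharp$ over this product, with $\ell(\hat u_j)\le C(M)$.

**Step 2: return to Lebesgue measure.** Fix a Lebesgue-generic $z_j\in G_j$ and consider
$$g_{j+2}\hat u_{j+1}\quad(z_{j+1}\in K_{j+1}),\qquad\qquad g_{j+1}^{-1}\hat u_{j+2}\quad(z_{j+2}\in K_{j+2}).\tag{5.3}$$
The first map is holomorphic in $z_{j+2}\in D_{L^\sharp}$ and the second in $z_{j+1}\in D_{L^\sharp}$. They agree almost everywhere on $K_{j+1}\times K_{j+2}$, because
$$g_{j+2}\hat u_{j+1}=g_{j+2}g_j\hat u_{j+2}=g_{j+1}^{-1}\hat u_{j+2}.$$
Let $u_j(z_j,\cdot)$ be their common extension to $D_L\times D_L$, given by Lemma 3.4.

For $i\ne j$, the subset of $K_i$ on which $\Lambda_{ij}+\Lambda_{ji}\le5\Theta_j(z_j)$ has measure at least $\frac12-\frac15>\frac14$. Lemma 3.4 therefore gives $\ell(u_j)\le5\Theta_j(z_j)+C(M)$, which proves (5.2).

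Finally, take Lebesgue-generic $(z_{k+1},z_{k+2})\in G_{k+1}\times G_{k+2}$. By (5.3), for $\mu_k$-almost every $z_k\in K_k$,
$$g_ku_{k+2}=g_kg_{k+1}\hat u_k=g_{k+2}^{-1}\hat u_k=u_{k+1}.$$
The two ends are holomorphic in $z_k$, so they agree on $D_L$ by Lemma 3.3(i). ∎

## 6. The structure of integrable weak connections

### 6.1. Frames under a small energy assumption

We need to propagate an integral bound from a cross to a bidisc, even when the energy on the bidisc is large.

**Lemma 6.1.** *There is an absolute constant $L_*\ge4$ with the following property. Let $G,G'\subset D_4^1$ have complements of area at most 1, and put $\mathbb X=(G\times D_{L_*})\cup(D_{L_*}\times G')$. If $\ell,f\ge0$ are locally integrable on $D_{L_*}^2$ and $i\partial\bar\partial\ell\ge-f\omega$, then*
$$\int_{D_1^2}\ell\le C\int_{\mathbb X}\ell+C\int_{D^2_{L_*}}f.$$

**Proof of Lemma 6.1.** Let $\psi_1(y)$ be the average of $\log|y-\zeta|$ over $\zeta\in G\cap\{|\zeta-3|<1\}$, a set of area at least 2. Define $\psi_2(w)$ in the same way from $G'$, and put $\psi=\psi_1(y)+\psi_2(w)$.

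The function $\psi$ is $C^1$ with bounded gradient. The form $\partial\bar\partial\psi$ is bounded, and vanishes almost everywhere outside $\{y\in G\}\cup\{w\in G'\}$. Moreover,
$$\psi\ge\log(1+|y|)+\log(1+|w|)-C,$$
while on $D_1^2$ we have $\psi\le2\log5$ and $\operatorname{Re}\partial_y\psi\le-1/50$.

Choose a smooth $\chi\ge0$ equal to 1 on $(-\infty,2\log5]$ and to 0 on $[4,\infty)$. Choose $L_*$ so that $\chi(\psi)$ has compact support in $D^2_{L_*}$. The form
$$\Psi=(2L_*^2-|y|^2-|w|^2)\,\chi(\psi)\,i\partial\psi\wedge\bar\partial\psi$$
is nonnegative. Since $\partial\psi\wedge\partial\psi=0$, applying $\partial$, $\bar\partial$ or $\partial\bar\partial$ to $\chi(\psi)\,\partial\psi\wedge\bar\partial\psi$ produces only bounded terms containing a factor $\partial\bar\partial\psi$. Thus
$$i\partial\bar\partial\Psi=-\chi(\psi)\,\omega\wedge i\partial\psi\wedge\bar\partial\psi+O(\mathbf 1_{\mathbb X}).$$
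The lemma follows from $\int\ell\,i\partial\bar\partial\Psi\ge-\int f\,\omega\wedge\Psi$. This inequality is justified by mollifying $\psi$ and using dominated convergence. ∎

**Proof of Theorem 1.4.** We argue by induction on $n$, starting from Proposition 2.2. Let $n\ge3$ and write
$$z=(z_1,z_2,z_3)=(x,y,w)\in\mathbb C^{n-2}\times\mathbb C\times\mathbb C.$$
Put $L_1=\max(L_*,4^\sharp)$ and $L=L_1^\sharp$. The constants $L_0,R,\varepsilon',\varepsilon$ are fixed below, in this order.

**Step 1: good slices.** Call $z_j\in D_4$ *good* if $A$ restricts, on the corresponding slice of $D_R^n$, to an integrable finite energy connection with curvature of $L^2$-norm less than $\varepsilon'$. If $\varepsilon/\varepsilon'$ is small, there is a Borel set $G_j$ of good values with $\mathfrak m(G_j)\ge1-\theta$.

The slices have dimension 2 or $n-1$. Given $L_0$, take $R$ large and $\varepsilon'$ small. The rescaled induction hypothesis gives on each good slice a frame $\varphi_j$ over $D_{4L_0}$, with mean value of $\ell(\varphi_j)$ at most $C$. By (2.3),
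$$\ell(\varphi_j)\le C_0+\Lambda_j\ \text{ on }D_{2L_0},\qquad\|\Lambda_j\|_{W^{1,2}(D_{2L_0})}\le1,\tag{6.1}$$
where the norm is taken on the slice and $C_0$ does not depend on $L_0$.

**Step 2: matching the frames.** Put $g_k=\varphi_{k+1}^{-1}\varphi_{k+2}$. For almost every $(z_{k+1},z_{k+2})\in G_{k+1}\times G_{k+2}$, both $\varphi_{k+1}$ and $\varphi_{k+2}$ restrict to frames in the variable $z_k\in D_{2L_0}$. Hence $(g_k)$ is a cocycle over $G_1\times G_2\times G_3$.

The function $\ell(g_k)$ is plurisubharmonic in $z_k$. By the mean value inequality, (5.1) holds with
$$\Lambda_{ij}=\frac{4^n}{|D_{2L_0}^{m_k}|}\int_{D_{2L_0}^{m_k}}(C_0+\Lambda_i)\,dz_k.$$
The $W^{1,1}(D_4)$-norms of these functions in $z_j$ are bounded by a constant $M$ independent of $L_0$. We now fix $L_0$ by Proposition 5.1 and obtain a trivialization $(u_j)$ of radius $L$.

The maps $s_2=\varphi_2u_2$ and $s_3=\varphi_3u_3$ are frames on almost all the slices of $D_L^n$ with $y\in G_2$ and with $w\in G_3$ respectively. They agree almost everywhere on $D_L^{n-2}\times G_2\times G_3$. By (5.2) and (6.1),
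$$\int_{D_L^n\cap\{y\in G_2\}}\ell(s_2)+\int_{D_L^n\cap\{w\in G_3\}}\ell(s_3)\le C.\tag{6.2}$$

**Step 3: filling in.** For almost every $x\in D_L^{n-2}$, apply Corollary 3.5 in the $(y,w)$-plane. It extends $s_2$ and $s_3$ to a frame $\varphi(x,\cdot,\cdot)$ on $D_{L_1}^2$. The resulting measurable map $\varphi$ on $D^n_{L_1}$ is a frame on almost every line in the directions $y$ and $w$.

Next consider a generic plane in the directions $(x_l,w)$. There $\varphi$ is a frame on almost every $w$-line. It is also a frame on almost every $x_l$-line with $w\in G_3$, because it equals $s_3$ on those lines. By Corollary 3.5, with the sets $D_4$ and $G_3$, it agrees almost everywhere on $D_4^2$ with a frame of this plane. Hence $\varphi$ is a frame on almost every coordinate line of $D_4^n$.

**Step 4: the estimate.** By (2.2), Lemma 6.1 applies to $\ell(\varphi)$ on almost every $(y,w)$-plane, with $f=C|F_A|$. Integrating over $x\in D_1^{n-2}$ and using (6.2) gives $\int_{D_1^n}\ell(\varphi)\le C$. By Lemma 2.1(iii), $\varphi$ is a frame on $D_1^n$. ∎

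### 6.2. Coherence and reflexivity

We use three classical facts.

**(a)** (Siu's slicing theorem [Siu].) Let $D\subset\mathbb C^{n-2}$ be a domain, and let $V$ be a holomorphic vector bundle on $D\times(D_b^2\setminus\overline{D_a^2})$, with $0<a<b$. Suppose that, for every $x$ in a nonempty open subset of $D$, the restriction of $V$ extends coherently to $\{x\}\times D_b^2$. Then $V$ extends coherently to $D\times D_b^2$. Taking the double dual, the extension may be chosen reflexive.

**(b)** A reflexive sheaf is locally free outside an analytic set of codimension at least 3, and is locally the kernel of a morphism of free sheaves [Ko, V.5]. Holomorphic functions extend across closed $\mathscr H^{2n-2}$-null sets [Sh1]. Hence sections of reflexive sheaves extend uniquely across such sets.

**(c)** Let $\mathscr H^{2n-4}(Z)=0$. Then almost every member of a parallel family of complex 2-planes misses $Z$. Almost every complex 2-plane through a given point $q$ misses $Z\setminus\{q\}$ [Sh1].

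**Proof of Theorem 1.3.** Write $\mathcal E=\mathcal E_A$. Let $Z$ be the closed set of points near which there is no frame. Outside $Z$, the sheaf $\mathcal E$ is locally free of rank $r$. By Theorem 1.4 and scaling, every $p\in Z$ satisfies, in local coordinates,
$$\liminf_{t\to0}\ t^{4-2n}\int_{B_t(p)}|F_A|^2>0.$$
Since $|F_A|^2\in L^1_{loc}$, it follows that $\mathscr H^{2n-4}(Z)=0$ [EG, §2.4.3]. For $n=2$ this means that $Z$ is empty.

Let $n\ge3$ and $p\in Z$. By (c), there are coordinates $(x,y,w)$ centred at $p$ in which $\{0\}\times\overline{D_3^2}$ meets $Z$ only at $p$. For a small polydisc $D'$, the set $D'\times(D_3^2\setminus\overline{D_1^2})$ misses $Z$. The set $Y$ of those $x\in D'$ for which $\{x\}\times\overline{D_3^2}$ meets $Z$ is closed and null.

By (a), there is a reflexive sheaf $\mathcal F$ on $D'\times D_3^2$ that is isomorphic to $\mathcal E$ on $D'\times(D_3^2\setminus\overline{D_1^2})$. Fix a concentric polydisc $D\Subset D'$, and put
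$$U=D\times D_2^2,\qquad\Omega=D\times(D_2^2\setminus\overline{D_1^2}).$$
We show that $\mathcal F\cong\mathcal E$ on $U$.

**Step 1: every $s\in\mathcal E(\Omega)$ extends uniquely to $\mathcal E(U)$.** On $(D\setminus Y)\times D_2^2$ the sheaf $\mathcal E$ is a vector bundle, trivial locally in $x$ by [G]. Hartogs' theorem extends $s$ uniquely to this set, which has full measure. The extension is holomorphic on almost every line in the directions $y$ and $w$.

On a generic $(x_l,y)$-plane, express $s$ in a frame given by Corollary 2.3. Its components are holomorphic on $\{1<|y|<2\}$, and they extend to $|y|<2$ for almost every $x_l$. Their Laurent coefficients of negative order therefore vanish. So $s$ is holomorphic on almost every $x_l$-line as well.

Choose $0\le\zeta\in C_c^\infty(D_2^2)$ with $\Delta\zeta=-1$ near $\overline{D_1^2}$. On each $(y,w)$-plane, test $\Delta\ell_s\ge-C|F_A|$ against $\zeta$. This bounds the integral of $\ell_s$ near $\overline{D_1^2}$ in terms of $\int|F_A|$ and its integral over a fixed compact subset of $D_2^2\setminus\overline{D_1^2}$. Integration in $x$ gives $\ell_s\in L^1_{loc}(U)$, and Lemma 2.1(iii) gives $s\in\mathcal E(U)$.

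**Step 2: comparison of the sheaves.** By Cartan's Theorem A, $\mathcal F$ has a finite presentation on $U$. Restrict its generators to $\Omega$ and extend them by Step 1. By uniqueness the extensions satisfy the same relations. We obtain a morphism $\Phi:\mathcal F\to\mathcal E$ on $U$ that is an isomorphism on $\Omega$.

Let $Z'$ be the union of $Z$ and the singular set of $\mathcal F$, and put $W=U\setminus Z'$. Both sheaves are vector bundles on $W$, and $\mathscr H^{2n-4}(Z')=0$. Given $q\in W$, use (c) to choose a 2-plane through $q$ that misses $Z'$ and is a graph over $D_2^2$ with values in $D$. On this graph the zero set of $\det\Phi$ is compact, hence empty. Thus $\Phi$ is an isomorphism on $W$.

For an open set $V\subset U$ consider
$$\mathcal F(V)\xrightarrow{\ \Phi\ }\mathcal E(V)\longrightarrow\mathcal E(V\cap W)\cong\mathcal F(V\cap W).$$
The second arrow is injective because $Z'$ is null. The composite is bijective by (b). Hence $\Phi$ is an isomorphism, and $\mathcal E$ is coherent and reflexive.

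**Step 3: the singular set.** Suppose that $\mathcal E$ is free near a point, and let the columns of $\varphi$ form a basis. Outside $Z$, the map $\varphi$ is a frame. The sheaf of the dual connection is also reflexive, so by (b) the columns of $(\varphi^{-1})^T$ are holomorphic across $Z$. Thus $\varphi$ is a frame near the point. It follows that $Z$ is the singular set of $\mathcal E$, which is analytic of codimension at least 3. ∎

### 6.3. Regularity and removal of singularities

**Proof of Corollary 1.5.** Near a point outside $Z$, take a frame $\varphi$. The trace of the first inequality in (2.2) gives $\Delta_\omega\ell(\varphi)\ge-C|c|$. Hence $\varphi$ and $\varphi^{-1}$ are locally bounded. By Lemma 2.1(i) and Fubini's theorem, $\bar\partial\varphi=-\alpha\varphi$ in $\mathcal D'$, so $\varphi\in W^{1,2}_{loc}$.

Put $h=\varphi^*\varphi$. Then $\varphi^{-1}d\varphi+\varphi^{-1}A\varphi=h^{-1}\partial h$, and
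$$\operatorname{tr}_\omega i\bar\partial(h^{-1}\partial h)=c\operatorname{Id}.$$
By [BS, Proposition 1], a $W^{1,2}$ weak solution of this equation with $h$ and $h^{-1}$ bounded is $C^{1,\gamma}$ for every $\gamma<1$. Schauder estimates make it smooth. The gauge $g=\varphi h^{-1/2}$ is unitary and of class $W^{1,2}_{loc}$, and $A^g$ is smooth. ∎

**Proof of Corollary 1.6.** Let $F$ be the curvature and let $B\Subset X$ be a coordinate ball. For $p\in B\setminus S$, the set $\Sigma_p$ of those $x\in B$ for which $[p,x]$ meets $S$ is closed and $\mathscr H^{2n-1}$-null. Parallel transport from $p$ gives a unitary trivialization on $B\setminus\Sigma_p$. Its connection form satisfies
$$|A_p(x)|\le|x-p|\int_0^1|F|\big((1-t)p+tx\big)\,dt.\tag{6.3}$$
Changing variables in $x$ for $t\ge1/2$ and in $p$ for $t\le1/2$ gives $\int_B\int_B|A_p|^2\le C(B)\int_B|F|^2$. Fix $p$ with $A_p\in L^2(B)$.

Near a point of $B\setminus S$, the gauge change $g$ from a smooth unitary trivialization is smooth off $\Sigma_p$, with $dg\in L^2$. Almost every real coordinate line misses $\Sigma_p$, so $g\in W^{1,2}$. Hence $dA_p+A_p\wedge A_p=F$ in $\mathcal D'(B\setminus S)$. Since $S$ has zero $W^{1,2}$-capacity [EG, §4.7] and $A_p\in L^2$, the identity holds on $B$.

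By Theorem 1.3, $\mathcal E_{A_p}$ is reflexive. By Lemma 2.1(iv), it extends the given bundle. By (b), any reflexive extension is the direct image of the bundle under $X\setminus S\hookrightarrow X$. The local extensions are therefore unique, and they glue. ∎

## Appendix A. Gauge extraction in critical dimension

The following statement is what allows us to omit the condition on slices from Definition 1.1.

**Proposition A.1.** *There are $\varepsilon,C>0$, depending on $r$, with the following property. If $A\in L^2(B_2)$ is a $\mathfrak u(r)$-valued 1-form on $B_2\subset\mathbb R^4$ with $\|F_A\|_{L^2}<\varepsilon$, then there is $\gamma\in W^{1,2}(B_1,U(r))$ with $\|A^\gamma\|_{W^{1,2}(B_1)}\le C\|F_A\|_{L^2(B_2)}$.*

For smooth connections on $\overline{B_1}$ this is Uhlenbeck's theorem [U]. As in [CR], we reduce to that case by replacing $A$, along a grid, with a smooth connection of controlled curvature. We carry out the replacement with the projections attached to almost flat cocycles, as in [CGM].

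**Proof of Proposition A.1.**

**Step 1: local gauges.** Let $\rho>0$ be small. By (2.1), choose a smooth $A'$ on $B_{3/2}$ with $\|A'-A\|_{L^2}+\|F_{A'}-F_A\|_{L^1}\le\rho^3$. For $i\in\rho\mathbb Z^4\cap B_{5/4}$ put
$$U_i=B_{2\rho}(i),\qquad U_i^*=B_{10\rho}(i),\qquad\delta_i=\rho^{-2}\int_{B_{20\rho}(i)}|F_{A'}|.$$
Then $\sum_i\delta_i^2\le C(\|F_A\|_{L^2}^2+\rho^2)$. Averaging (6.3) over the centre, we find smooth unitary gauges $g_i$ on $U_i^*$ such that $a_i=(A')^{g_i}$ satisfies $\int_{U_i^*}|a_i|\le C\rho^3\delta_i$.

When $U_i\cap U_j\ne\emptyset$, let $c_{ij}$ be the mean of $g_i^{-1}g_j$ over $U_i^*\cap U_j^*$. We have $|d(g_i^{-1}g_j)|\le|a_i|+|a_j|$. If $U_i$ and $U_j$ also meet $U_k$, Poincaré's inequality gives
$$\int_{U_k}|g_i^{-1}g_j-c_{ij}|\le C\rho^4\delta_k.\tag{A.1}$$
For fixed $k$, evaluating the $g_i$ at a suitable point of $U_k$ gives constant unitary matrices $b_i$ with $|c_{ij}-b_i^{-1}b_j|\le C\delta_k$.

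**Step 2: the smooth replacement.** Choose real $\chi_i\in C_c^\infty(U_i)$ with $\sum_i\chi_i^2=1$ near $\overline{B_1}$ and $|d\chi_i|\le C/\rho$. Consider the Hermitian block matrix $M=(\chi_i\chi_jc_{ij})$.

On $U_k\cap\overline{B_1}$, compare it with $M_0=J_0J_0^*$, where $J_0$ is the block column $(\chi_ib_i^{-1})$. We have $J_0^*J_0=1$ and $J_0^*dJ_0=0$. So $M_0$ is a projection of rank $r$ whose image carries a flat induced connection. Moreover,
$$|M-M_0|+\rho|d(M-M_0)|\le C\delta_k.$$
For small $\varepsilon$ and $\rho$, the spectral projection $\Pi$ of $M$ onto the eigenvalues greater than $1/2$ is smooth and has rank $r$. By the resolvent formula, $\Pi-M_0$ satisfies the same estimate.

The curvature $\Pi\,d\Pi\wedge d\Pi$ of the image of $\Pi$ is therefore at most $C\delta_k\rho^{-2}$ on $U_k\cap\overline{B_1}$. Uhlenbeck's theorem gives an orthonormal basis $e$ of this image, of class $W^{2,2}$, such that $a=e^*de$ satisfies
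$$\|a\|_{W^{1,2}(B_1)}\le C(\|F_A\|_{L^2}+\rho).$$

**Step 3: passage to the limit.** Let $J$ be the block column $(\chi_ig_i^{-1})$. Put $P=JJ^*$ and $\gamma_\rho=J^*e$. Then
$$\tilde A:=J^*dJ=A'-\sum_i\chi_i^2\,g_ia_ig_i^{-1}.$$
We have $\sum_i\|a_i\|_{L^1}=O(\rho)$, so $\tilde A\to A$ in $L^1(B_1)$. By (A.1), $\|P-\Pi\|_{L^1(B_1)}=O(\rho^2)$. Using $P\,dP\,P=\Pi\,d\Pi\,\Pi=0$, we compute
$$d\gamma_\rho+\tilde A\gamma_\rho-\gamma_\rho a=J^*(dP+d\Pi)e=J^*\big(dP\,(\Pi-P)+(P-\Pi)\,d\Pi\big)e.$$
Since $|dP|+|d\Pi|\le C/\rho+C\sum_i\mathbf 1_{U_i}|a_i|$, the right side tends to zero in $L^1$. Also $\gamma_\rho^*\gamma_\rho-1=e^*(P-\Pi)e\to0$ in $L^1$.

The maps $\gamma_\rho$ are bounded in $W^{1,1}\cap L^\infty$. Along a subsequence they converge almost everywhere to a unitary map $\gamma$, and $a$ converges weakly in $W^{1,2}$ to some $a_0$. In the limit $d\gamma+A\gamma=\gamma a_0$. Hence $\gamma\in W^{1,2}$ and $A^\gamma=a_0$. ∎

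## Appendix B. Sharpness of the assumptions

The first example is the 't Hooft ansatz with infinitely many centres.

**Proposition B.1.** *There is a $\mathfrak u(2)$-valued 1-form $A$ on $\mathbb C^2$ that satisfies (1.1), belongs to $W^{1,p}\cap L^{2p}$ for all $1<p<2$ on bounded sets, and for which $\mathcal E_A$ is not coherent at the origin.*

The integrability stated in the introduction is meant in this local sense.

**Proof of Proposition B.1.** Let $a_j=(1/j,e^{-j})$, $\rho_j=2^{-j}$ and $S=\{0,a_1,a_2,\dots\}$. Put
$$V=1+\sum_j\frac{\rho_j^2}{|z-a_j|^2},\qquad\beta=V_{z_2}\,d\bar z_1-V_{z_1}\,d\bar z_2,\qquad\alpha=\frac1V\begin{pmatrix}\frac12\bar\partial V&\beta\\0&-\frac12\bar\partial V\end{pmatrix},$$
and $A=\alpha-\alpha^*$. Off $S$, the function $V$ is harmonic, so $\bar\partial\beta=0$ and (1.1) holds. By the Cauchy–Schwarz inequality,
$$|A|^2+|\nabla A|\le C\sum_j\frac{\rho_j^2}{|z-a_j|^2\,(|z-a_j|^2+\rho_j^2)}.$$
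For $1<p<2$, the $j$-th term has $L^p$-norm $C_p\rho_j^{4/p-2}$, and these norms are summable. Since $S$ is closed and countable, $A\in W^{1,p}_{loc}\cap L^{2p}_{loc}$ and (1.1) holds on $\mathbb C^2$.

Let $s=(V^{-1/2}f_1,V^{1/2}f_2)$ be holomorphic on a ball about $0$. Off $S$, this means $\bar\partial f_2=0$ and $\bar\partial f_1=-f_2\beta$. The function $f_2$ extends across $S$. Integrate $f_2\beta\wedge dz_1\wedge dz_2$ over a small sphere about $a_j$. Stokes' theorem and the Bochner–Martinelli formula give $f_2(a_j)=0$ for all large $j$.

If $f_2\ne0$, write $f_2=z_2^kf$ with $f(\cdot,0)\not\equiv0$. Then $|f(a_j)|\ge cj^{-m}-Ce^{-j}>0$ for some $m$ and all large $j$, a contradiction. Thus every section on a ball about $0$ has $f_2=0$.

Near each point outside $S$, however, Dolbeault's lemma gives a section with $f_2=1$. So $\mathcal E_A$ is not finitely generated near $0$. ∎

**Remark B.2.** The flat line bundle with holonomy $-1$ on $\mathbb C^2\setminus\mathbb R^2$ has no reflexive extension. Such an extension would be a line bundle, with a nowhere vanishing section $f$ on a ball $B$ about $0$. Then $f^2$ would be a holomorphic function on $B\setminus\mathbb R^2$ with no single-valued square root. But $f^2$ and $f^{-2}$ extend across the totally real plane, so $f^2$ has a square root on $B$. Products with $\mathbb C^{n-2}$ show that the hypothesis $\mathscr H^{2n-2}(S)=0$ in Corollary 1.6 cannot be relaxed to local finiteness.
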